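\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Nm}{Nm}

\title{The Number of Solutions of Unit Equations\\ in Four or More Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of non-degenerate solutions of $x_1+\cdots+x_k=1$ in a
multiplicative group of complex numbers of rank $r$ is at most exponential
in $r$, by a theorem of J.-H.~Evertse, H.~P.~Schlickewei and W.~M.~Schmidt.
T.~Bloom, W.~Sawin, C.~Schildkraut and D.~Zhelezov recently showed that
exponential growth occurs when $k$ is sufficiently large. We show that it
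occurs for every $k\ge4$. More precisely, there is an absolute constant $c>0$
such that for all $k\ge 4$ and $r\ge1$ some group of real numbers of rank at
most $r$ contains at least $k^{ckr}$ non-degenerate solutions. We also show,
for every $k\ge4$, that the number of solutions in $S$-units of a number field
can be exponential in the cardinality of $S$. The examples come from infinite
towers of number fields in which many small primes have residue degree at most
$2$, together with a congruence argument of S.~Konyagin and K.~Soundararajan.
The cases $k=2$ and $k=3$ are not decided.
\end{abstract}

\section{Introduction}

In how many ways can $1$ be written as a sum of $k$ elements of a
multiplicative group? Let $\Gamma$ be a subgroup of $\C^{\times}$ whose
{\it rank}, the dimension of $\Gamma\otimes\Q$, is finite. The {\it unit
equation} in $k$ variables is
\begin{equation}
\label{eq:unit}
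x_1+x_2+\cdots+x_k=1, \qquad x_1,\ldots,x_k\in\Gamma .
\end{equation}
A solution is called {\it non-degenerate} if $\sum_{i\in I}x_i\ne0$ for every
non-empty $I\subseteq\{1,\ldots,k\}$. Only these solutions are counted, since
a vanishing subsum can be multiplied by any element of $\Gamma$. We write
$U_k(r)$ for the supremum of the number of non-degenerate solutions of
(\ref{eq:unit}) over all groups of rank at most $r$. The problem is to find
how $U_k(r)$ grows with $r$.

The classical examples are groups of $S$-units. If $K$ is a number field and
$S$ is a finite set of places of $K$, always assumed to contain the
archimedean ones, then $\OO_S^{\times}$ is the group of elements of
$K^\times$ which are units at every place outside $S$. Its rank is $\#S-1$.

\subsection{Upper and Lower Bounds}

J.-H.~Evertse \cite{evertse84} bounded the number of solutions of $x_1+x_2=1$
in $S$-units by an exponential function of $\#S$, and F.~Beukers and
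H.~P.~Schlickewei \cite{BS} showed that $U_2(r)$ is at most exponential in
$r$. For general $k$, Evertse \cite{evertse95} proved that there are at most
$(2^{35}k^2)^{k^3\#S}$ non-degenerate solutions in $S$-units, and Evertse,
Schlickewei and W.~M.~Schmidt \cite{ESS} proved that $U_k(r)$ is at most
exponential in $r$. We quote the latter result in the sharper form obtained in
\cite{AV}, applied to the group $\Gamma^k$.

\begin{theorem}[F.~Amoroso, E.~Viada]
\label{thm:upper}
For all $k\ge2$ and $r\ge 0$,
\[
U_k(r)\le (8k)^{4k^4(k+kr+1)}.
\]
\end{theorem}

The known examples in $\Q^{\times}$ have far fewer solutions. P.~Erd\H{o}s,
C.~Stewart and R.~Tijdeman \cite{EST} found sets of $s$ primes for which the
equation in two variables has $\exp((4-\epsilon)(s/\log s)^{1/2})$ solutions,
and S.~Konyagin and K.~Soundararajan \cite{KS} raised this to
$\exp(s^{2-\sqrt2-\epsilon})$. In $k$ variables, Evertse, P.~Moree, Stewart and
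Tijdeman \cite{EMST} obtained $\exp(c_k s^{1-1/k}(\log s)^{-1/k})$ solutions.
It was therefore thought possible that $U_k(r)$ is subexponential in $r$; see
the discussion in \cite[\S6]{BSSZ}. For large $k$ this was refuted in
\cite{BSSZ}, by means of units in number fields of large degree.

\begin{theorem}[T.~Bloom, W.~Sawin, C.~Schildkraut, D.~Zhelezov]
\label{thm:bssz}
There is an absolute constant $C$ such that, for each $k\ge C$,
\[
U_k(r)\ge \exp\left(C^{-1}\,r\,k\log k\right)
\qquad\mbox{for infinitely many } r.
\]
\end{theorem}

The constant $C$ is not specified in \cite{BSSZ}. The argument given there
requires $k$ to be large in terms of the root discriminant of a class field
tower, and so it does not apply to equations in few variables.

\subsection{Equations in Four or More Variables}

Our main result is that four variables suffice.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ with the following property. For all
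integers $k\ge4$ and $r\ge1$ there is a finitely generated group
$\Gamma\subset\R^{\times}$ of rank at most $r$ for which (\ref{eq:unit}) has
at least $k^{ckr}$ non-degenerate solutions.
\end{theorem}

Together with Theorem~\ref{thm:upper}, this determines the order of growth of
$\log U_k(r)$.

\begin{corollary}
For every fixed $k\ge4$, the ratio $r^{-1}\log U_k(r)$ lies between two
positive constants for all $r\ge1$.
\end{corollary}

For each fixed $k$ the groups may be taken to be full groups of $S$-units.
Thus the dependence on $\#S$ in the bound of \cite{evertse95} is also of the
right order.

\begin{theorem}
\label{thm:sunit}
For every $k\ge4$ there is $c_k>0$ with the following property. For every
sufficiently large integer $s$ there are a totally real number field $K$ and a
set $S$ of exactly $s$ places of $K$ such that (\ref{eq:unit}) has at least
$\exp(c_ks)$ non-degenerate solutions in $\OO_S^{\times}$.
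\end{theorem}

The degree of $K$ grows linearly with $s$, so Theorem~\ref{thm:sunit} has no
bearing on the conjectures of \cite{EST} about rational $S$-units. The
constants $c$ and $c_k$ are effective but very small. We obtain no exponential
lower bound for $k=2$ or $k=3$, and in Section~\ref{sec:remarks} we indicate
why the method stops at $4$.

Quantitative forms of the Mordell--Lang theorem for tori
\cite{remond,AV} bound a number of cosets by an exponential function of the
rank. Theorem~\ref{thm:main} shows that this is unavoidable already for a
linear variety of dimension $3$.

\begin{corollary}
Let $V\subset(\C^{\times})^4$ be defined by $x_1+x_2+x_3+x_4=1$. For every
$r\ge1$ there is a subgroup $\Lambda\subset(\C^\times)^4$ of rank at most $4r$
such that at least $4^{4cr}$ translates of subtori, each contained in $V$, are
needed to cover $V\cap\Lambda$.
\end{corollary}

\begin{proof}
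Take $\Lambda=\Gamma^4$ with $\Gamma$ as in Theorem~\ref{thm:main}. If
$(x_1,\ldots,x_4)$ lies on a translate of positive dimension contained in $V$,
then $\sum_i x_it^{m_i}=1$ identically in $t$ for some integers $m_i$, not all
zero. The coefficient of a non-zero power of $t$ gives a vanishing subsum.
Hence each non-degenerate solution requires a translate of its own.
\end{proof}

\subsection{Number Fields with Many Primes of Small Norm}

We need fields of arbitrarily large degree which have a small discriminant and
many prime ideals of small norm.

\begin{theorem}
\label{thm:tower}
There is an absolute constant $C_0\ge1$ with the following property. Let
$w\ge3$ be an integer and let $n\ge 1$ be a power of $2$. Then there is a
totally real field $K$ of degree $n$, whose discriminant satisfies
\[
D\le (C_0\,w\log w)^{3wn},
\]
and which has at least $w^2n/2$ prime ideals of norm at most
$(C_0\,w^2\log w)^2$.
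\end{theorem}

Theorem~\ref{thm:tower} is an application of a known method, that of cutting a
Golod--Shafarevich tower by powers of Frobenius elements, developed by
F.~Hajir, C.~Maire and R.~Ramakrishna \cite{HMR}. Towers of this kind underlie
OpenAI's counterexample to the unit distance conjecture \cite{unit} and
Sawin's quantitative version of it \cite{sawin}. In \cite{unit} the primes are
made to split completely, and their size is of no consequence for the main
theorem. For us the size is decisive. By allowing residue degree $2$ we are
free to use the smallest primes in a progression, and all the norms are then at
most $w^{4+o(1)}$.

The exponent $4$ reappears in the following statement, in which $hA$ denotes
the set of sums of $h$ elements of $A$.

\begin{theorem}
\label{thm:sumset}
For every integer $h\ge1$ and every $\epsilon>0$ there are a constant
$C(h,\epsilon)$ and arbitrarily large finite sets $A\subset\R^{\times}$ such
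that $A$ generates a group of rank at most $C(h,\epsilon)\log\#A$ and
\[
\#(hA)\le(\#A)^{4+\epsilon}.
\]
\end{theorem}

With $h=5$ it follows that some number is a sum of five elements of $A$ in at
least $(\#A)^{1-\epsilon}$ ways. For sums of four elements this reasoning just
fails, and a further step is required.

\subsection{Solutions in a Given Field}

That step is supplied by the next theorem. Its proof adapts the argument of
Konyagin and Soundararajan \cite[\S2]{KS} from two variables over $\Q$ to four
variables over a totally real field, with explicit dependence on the degree
and the discriminant.

\begin{theorem}
\label{thm:count}
Let $K$ be a totally real field of degree $n$ and discriminant $D$ which has
at least $2N$ prime ideals of norm at most $q$. Let $a$ and $b$ be integers
with $1\le b\le a\le N$ and
\begin{equation}
\label{eq:hyp}
\binom Na\ge 30\cdot 2^nDq^{b}.
\end{equation}
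Then there is a set $S$ of places of $K$ with
\begin{equation}
\label{eq:size}
\#S\le 2N+3n+2\log_2D+a\log_2q
\end{equation}
such that the number of non-degenerate solutions of $x_1+x_2+x_3+x_4=1$ in
$\OO_S^{\times}$ is at least
\begin{equation}
\label{eq:count}
\binom Na^{4}\binom Nb\,
\frac{1}{4\cdot384^{\,n}\,D^{6}\,q^{a}\,(1+b\log_2q)}.
\end{equation}
\end{theorem}

\section{The Proof of Theorem~\ref{thm:tower}}

For a finitely generated pro-$2$ group $G$, let $d(G)$ be the minimal number of
generators and let $\varrho(G)$ be the minimal number of relations in a
pro-$2$ presentation on $d(G)$ generators. We use two classical facts.

\begin{enumerate}
\item[(i)] If $G$ is a non-trivial finite $2$-group, then
$\varrho(G)>d(G)^2/4$. This is the theorem of Golod and Shafarevich \cite{GS}
in the form due to Gasch\"utz and Vinberg; see \cite[Chapter~7]{koch}.

\item[(ii)] Let $T$ be a finite set of odd primes, and let $G_T$ be the Galois
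group of the maximal totally real pro-$2$ extension of $\Q$ unramified at all
primes outside $T$. Then $\varrho(G_T)\le d(G_T)+1$. This is due to
Shafarevich; see \cite[Theorems~11.5 and~11.8]{koch}, and also
\cite[\S2]{unit}.
\end{enumerate}

Let $T$ consist of the first $3w$ primes congruent to $1$ modulo $4$, and let
$P$ consist of the first $w^2$ primes congruent to $3$ modulo $4$. The $j$th
prime in either progression is $O(j\log j)$, so there is an absolute constant
$C_0\ge1$ with
\begin{equation}
\label{eq:primes}
\max T\le C_0\,w\log w\qquad\mbox{and}\qquad \max P\le C_0\,w^2\log w .
\end{equation}
The real quadratic fields unramified outside $T$ are the fields $\Q(\sqrt m)$
with $m>1$ a product of distinct elements of $T$. Hence $d(G_T)=3w$, and by
(ii) the group $G_T$ has a presentation with $3w$ generators and at most
$3w+1$ relations.

The sets $P$ and $T$ are disjoint, so each $p\in P$ has a Frobenius element
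$F_p\in G_T$, defined up to conjugacy. Let $G$ be the quotient of $G_T$ by the
closed normal subgroup generated by the elements $F_p^2$ with $p\in P$.
Squares lie in the Frattini subgroup of a pro-$2$ group, and therefore
$d(G)=3w$. Since $w\ge3$,
\[
\varrho(G)\le 3w+1+w^2\le\frac{9w^2}{4}=\frac{d(G)^2}{4}.
\]
By (i), $G$ is infinite. It thus has arbitrarily large finite quotients, and as
these are $2$-groups, it has a quotient of order exactly $n$. Let $K$ be the
corresponding Galois extension of $\Q$.

The field $K$ is totally real and unramified outside $T$. The ramification is
tame, because $n$ is a power of $2$ and the primes in $T$ are odd. The exponent
of each $\ell\in T$ in $D$ is consequently less than $n$, and
\[
D\le\prod_{\ell\in T}\ell^{\,n}\le(C_0\,w\log w)^{3wn}.
\]
Each $p\in P$ is unramified in $K$ with residue degree $1$ or $2$. It therefore
lies below at least $n/2$ prime ideals, each of norm at most $p^2$. The theorem
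now follows from (\ref{eq:primes}). \qed

\section{The Proof of Theorem~\ref{thm:count}}

\subsection{Remarks on the Proof}
\label{sec:remarks}

This subsection is informal, and nothing later depends on it. Suppose that a
box contains about $X$ integers of $K$, and that a set $A$ of about
$X^{\sigma}$ of them lies in a group of small rank. Some element of a slightly
larger box is then a sum of $k$ elements of $A$ in about $X^{k\sigma-1}$ ways.
This is the argument of \cite{EST}, and it succeeds when $k\sigma>1$. The
fields of Theorem~\ref{thm:tower} allow any $\sigma<1/4$, with $\log X$
proportional to the rank.

Following \cite{KS}, we introduce about $X^{\gamma\sigma}$ moduli of norm about
$X^{\gamma}$, also built from small primes. Each modulus divides
$\alpha_1+\alpha_2-\alpha_3-\alpha_4$ for at least $X^{4\sigma-\gamma}$
quadruples from $A$, and the quotients take only about $X^{1-\gamma}$ values.
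Some quotient therefore occurs about $X^{(4+\gamma)\sigma-1}$ times. If
$\gamma<\sigma$, the degenerate quadruples are negligible. We will take
$\gamma=1/5$, for which it is enough that $\sigma>5/21$.

If the elements of $A$ were randomly distributed in the box, one would expect
non-degenerate relations among $k+1$ of them only when $(k+1)\sigma>1$. For
$\sigma<1/4$ this excludes $k\le3$. It seems, then, that the remaining cases
call for different fields rather than a better count.

\subsection{Definitions and Notation}

Throughout this section $K$ is totally real, of degree $n$ and discriminant
$D$, with ring of integers $\OO_K$. All ideals are non-zero, and $\Nm\mf f$ is
the norm of the fractional ideal $\mf f$. For $\alpha\in K$ we put
\[
\|\alpha\|=\max_{\tau:K\to\R}|\tau(\alpha)|.
\]
If $\alpha\neq0$ then $\Nm(\alpha\OO_K)\le\|\alpha\|^n$. In particular
$\|\alpha\|\ge1$ for every non-zero $\alpha\in\OO_K$.

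A quadruple $(\alpha_1,\alpha_2,\alpha_3,\alpha_4)$ will be called {\it good}
for an integral ideal $\mf m$ if
\[
\alpha_1+\alpha_2-\alpha_3-\alpha_4\in\mf m
\]
and no non-empty subsum of $\alpha_1,\alpha_2,-\alpha_3,-\alpha_4$ vanishes.

\subsection{Steps in the Proof}

We need three lemmas, which are proved at the end of the section. The first
passes from ideals to elements.

\begin{lemma}
\label{lemma:gen}
Let $\mathcal F$ be a finite non-empty set of fractional ideals of $K$. There
are an integral ideal $\mf c$ with $\Nm\mf c\le\sqrt D$, a subset
$\mathcal F'\subseteq\mathcal F$ with
$\#\mathcal F'\ge\#\mathcal F/(2^nD)$, and for each $\mf f\in\mathcal F'$ an
element $\alpha_{\mf f}\in K^\times$ such that
\[
\alpha_{\mf f}\OO_K=\mf f\mf c
\qquad\mbox{and}\qquad
\|\alpha_{\mf f}\|^n\le\sqrt D\,\Nm\mf f .
\]
\end{lemma}

\begin{lemma}
\label{lemma:box}
If $H\ge1$, then at most $(3H)^n$ elements $\alpha\in\OO_K$ satisfy
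$\|\alpha\|\le H$.
\end{lemma}

\begin{lemma}
\label{lemma:cong}
Let $\mf m$ be an integral ideal and let $A\subset\OO_K$ be a finite set with
$\#A\ge30\Nm\mf m$. Then at least $(\#A)^4/(2\Nm\mf m)$ quadruples in $A^4$ are
good for $\mf m$.
\end{lemma}

Choose disjoint sets $\mathcal P_1$ and $\mathcal P_2$, each consisting of $N$
prime ideals of norm at most $q$. Apply Lemma~\ref{lemma:gen} to the products
of $a$ distinct elements of $\mathcal P_1$. This gives an integral ideal
$\mf c$ with $\Nm\mf c\le\sqrt D$ and a set $A\subset\OO_K$ with
\begin{equation}
\label{eq:A}
\#A\ge\frac1{2^nD}\binom Na
\qquad\mbox{and}\qquad
\|\alpha\|^n\le\sqrt D\,q^a\quad\mbox{for all }\alpha\in A.
\end{equation}
Each $\alpha\in A$ generates an ideal $\mf a\mf c$, where $\mf a$ is a product
of primes in $\mathcal P_1$.

Next consider the products $\mf m$ of $b$ distinct elements of $\mathcal P_2$.
Their norms lie between $1$ and $q^b$. Hence there is a power of two $M\ge1$
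such that at least $\binom Nb/(1+b\log_2q)$ of them satisfy
\[
M\le\Nm\mf m<2M.
\]
Apply Lemma~\ref{lemma:gen} to the {\it inverses} of these ideals. We obtain a
set $\mathcal M$ of such ideals $\mf m$ with
\begin{equation}
\label{eq:M}
\#\mathcal M\ge\frac{1}{2^nD\,(1+b\log_2q)}\binom Nb,
\end{equation}
an integral ideal $\mf d$ with $\Nm\mf d\le\sqrt D$, and for each
$\mf m\in\mathcal M$ an element $\mu_{\mf m}$ such that
\begin{equation}
\label{eq:mu}
\mu_{\mf m}\OO_K=\mf m^{-1}\mf d
\qquad\mbox{and}\qquad
\|\mu_{\mf m}\|^n\le\frac{\sqrt D}{M}.
\end{equation}

Let $\mathcal T$ be the set of tuples
$(\mf m,\alpha_1,\alpha_2,\alpha_3,\alpha_4)\in\mathcal M\times A^4$ in which
the quadruple is good for $\mf m$. By (\ref{eq:hyp}) and (\ref{eq:A}) we have
$\#A\ge30q^b\ge30\Nm\mf m$ for every $\mf m\in\mathcal M$. Thus
Lemma~\ref{lemma:cong} gives
\begin{equation}
\label{eq:T}
\#\mathcal T\ge\frac{(\#A)^4\,\#\mathcal M}{4M}.
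\end{equation}
To each tuple in $\mathcal T$ we attach the number
\[
u=\mu_{\mf m}(\alpha_1+\alpha_2-\alpha_3-\alpha_4).
\]
The first factor lies in $\mf m^{-1}$, the second lies in $\mf m$, and neither
is zero. So $u$ is a non-zero element of $\OO_K$. By (\ref{eq:A}) and
(\ref{eq:mu}),
\begin{equation}
\label{eq:u}
1\le\|u\|^n\le\frac{4^nDq^a}{M}.
\end{equation}
By Lemma~\ref{lemma:box} there are at most $12^nDq^a/M$ possible values of $u$.
Comparing with (\ref{eq:T}), we may fix a value $u$ which is attached to at
least
\begin{equation}
\label{eq:popular}
\frac{(\#A)^4\,\#\mathcal M}{4\cdot12^nDq^a}
\end{equation}
tuples. Since $2^5\cdot12=384$, the bounds (\ref{eq:A}) and (\ref{eq:M}) show
that (\ref{eq:popular}) is at least (\ref{eq:count}).

Each of these tuples yields the solution
\[
(x_1,x_2,x_3,x_4)=\frac{\mu_{\mf m}}{u}\,
(\alpha_1,\alpha_2,-\alpha_3,-\alpha_4)
\]
of $x_1+x_2+x_3+x_4=1$, which is non-degenerate because the quadruple is good.
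Different tuples yield different solutions. Indeed, if
$\alpha_1\OO_K=\mf a\mf c$, then
\[
ux_1\,\mf c^{-1}\mf d^{-1}=\mf a\,\mf m^{-1}.
\]
Here $u$, $\mf c$ and $\mf d$ are fixed, and $\mathcal P_1$ and $\mathcal P_2$
are disjoint, so $x_1$ determines $\mf m$. This in turn determines
$\mu_{\mf m}$, and the $\alpha_i$ can then be read off from the $x_i$.

Finally, let $S$ consist of the $n$ archimedean places, the $2N$ primes in
$\mathcal P_1\cup\mathcal P_2$, and the primes dividing $u\mf c\mf d$. All the
$x_i$ are $S$-units. By (\ref{eq:u}) the integral ideal $u\mf c\mf d$ has norm
at most $4^nD^2q^a$, and so it has at most $2n+2\log_2D+a\log_2q$ prime
divisors. This proves (\ref{eq:size}), and with it the theorem. \qed

\subsection{The Proof of Lemma~\ref{lemma:gen}}

The real embeddings of $K$ identify $\mf f\in\mathcal F$ with a lattice in
$\R^n$ of covolume $\sqrt D\Nm\mf f$. By Minkowski's theorem, applied to a
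closed cube, there is a non-zero $\alpha_{\mf f}\in\mf f$ with
$\|\alpha_{\mf f}\|^n\le\sqrt D\Nm\mf f$. The ideal
$\alpha_{\mf f}\mf f^{-1}$ is then integral, of norm at most $\sqrt D$. The
number of integral ideals of norm at most $\sqrt D$ does not exceed
\[
\sum_{\mf c}\frac{D}{(\Nm\mf c)^2}=D\,\zeta_K(2)\le D\,\zeta(2)^n\le2^nD .
\]
Hence $\alpha_{\mf f}\mf f^{-1}$ takes the same value for at least
$\#\mathcal F/(2^nD)$ of the ideals $\mf f$. \qed

\subsection{The Proof of Lemma~\ref{lemma:box}}

This is the standard packing argument; compare \cite[\S3]{BSSZ}. Distinct
$\alpha,\beta\in\OO_K$ satisfy $\|\alpha-\beta\|\ge1$. The open cubes of side
$1$ centered at the points being counted are therefore disjoint, and they lie
in a cube of side $2H+1\le3H$. The lemma follows on comparing volumes. \qed

\subsection{The Proof of Lemma~\ref{lemma:cong}}

For each residue class $\xi$ modulo $\mf m$, let $\nu(\xi)$ be the number of
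pairs $(\alpha_1,\alpha_2)\in A^2$ with $\alpha_1+\alpha_2\in\xi$. By the
Cauchy--Schwarz inequality, the number of quadruples with
$\alpha_1+\alpha_2-\alpha_3-\alpha_4\in\mf m$ is
\[
\sum_{\xi}\nu(\xi)^2\ge\frac1{\Nm\mf m}\Big(\sum_\xi\nu(\xi)\Big)^2
=\frac{(\#A)^4}{\Nm\mf m}.
\]
There are $15$ non-empty subsums, and the vanishing of any one of them
determines one of the $\alpha_i$ in terms of the other three. The number of
quadruples with a vanishing subsum is thus at most
$15(\#A)^3\le(\#A)^4/(2\Nm\mf m)$. \qed

\section{The Proofs of Theorem~\ref{thm:sunit} and Theorem~\ref{thm:sumset}}

In this section $w$ is a large even integer, $n$ is a power of $2$, and $K$ is
the field given by Theorem~\ref{thm:tower}. We put $q=(C_0w^2\log w)^2$ and
\[
W=w^{wn}.
\]
The symbol $o(1)$ stands for a quantity which tends to $0$ as $w\to\infty$,
{\it uniformly in $n$}. In this notation
\begin{equation}
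\label{eq:asym}
D\le W^{3+o(1)}\qquad\mbox{and}\qquad q^{wn}=W^{4+o(1)}.
\end{equation}
We will also use the inequality $\binom Na\ge(N/a)^a$.

\subsection{The Case of Four Variables}
\label{sec:four}

We apply Theorem~\ref{thm:count} with
\[
N=\frac{w^2n}{4},\qquad a=100\,wn\qquad\mbox{and}\qquad b=20\,wn .
\]
These are integers, $b\le a\le N$ when $w\ge400$, and $K$ has at least $2N$
prime ideals of norm at most $q$. We have
\[
\binom Na\ge\Big(\frac w{400}\Big)^{100wn}=W^{100+o(1)}
\qquad\mbox{and}\qquad
\binom Nb\ge\Big(\frac w{80}\Big)^{20wn}=W^{20+o(1)},
\]
while (\ref{eq:asym}) gives $q^a=W^{400+o(1)}$ and $q^b=W^{80+o(1)}$. The right
hand side of (\ref{eq:hyp}) is therefore at most $W^{83+o(1)}$, and
(\ref{eq:hyp}) holds for large $w$. Moreover,
\[
4\cdot384^{\,n}(1+b\log_2q)\le\big(1536\,(1+20w\log_2q)\big)^n=W^{o(1)}.
\]
It follows that (\ref{eq:count}) is at least
\[
W^{4\cdot100+20-6\cdot3-400+o(1)}=W^{2+o(1)}.
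\]
The right hand side of (\ref{eq:size}) is $w^2n/2+O(nw\log w)$, with an
absolute implied constant.

We may therefore fix a single value of $w$ such that, for every power of two
$n$, there are a totally real field of degree $n$ and a set $S$ of at most
$w^2n$ places for which the equation in four variables has at least $w^{wn}$
non-degenerate solutions in $\OO_S^\times$.

\subsection{The Case of More Variables}

Variables can be added at little cost.

\begin{lemma}
\label{lemma:pad}
Let $\mathcal X$ be a finite set of non-degenerate solutions of
$x_1+\cdots+x_m=1$ in complex numbers. There is an integer $j$ with
$2\le j\le2^{m+1}$ such that, for at least half of the elements of
$\mathcal X$,
\begin{equation}
\label{eq:pad}
\Big(\frac{x_1}j,\ldots,\frac{x_m}j,\frac{j-1}j\Big)
\end{equation}
is a non-degenerate solution of the equation in $m+1$ variables.
\end{lemma}

\begin{proof}
The coordinates of (\ref{eq:pad}) add up to $1$. A subsum can vanish only if
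$\sum_{i\in I}x_i=1-j$ for some non-empty $I\subseteq\{1,\ldots,m\}$. For a
given element of $\mathcal X$ this happens for at most $2^m-1$ of the
$2^{m+1}-1$ values of $j$. Averaging over $j$ proves the lemma.
\end{proof}

Let $k\ge4$. We start with the solutions of Section~\ref{sec:four} and apply
Lemma~\ref{lemma:pad} for each $m$ with $4\le m<k$. Every integer $j$ that is
used is at most $2^k$, so the new solutions are $S$-units once we add to $S$
the primes of $K$ above the rational primes up to $2^k$. There are at most
$2^kn$ of these. We now have
\[
\#S\le(w^2+2^k)\,n,
\]
and at least $2^{4-k}w^{wn}$ non-degenerate solutions in $k$ variables.

Given a large integer $s$, let $n$ be the largest power of $2$ with
$(w^2+2^k)n\le s$, and enlarge $S$ until $\#S=s$. Since
$n>s/(2w^2+2^{k+1})$, the number of solutions is at least $\exp(c_ks)$ for a
suitable $c_k>0$ and all large $s$. This proves Theorem~\ref{thm:sunit}. \qed

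\subsection{The Proof of Theorem~\ref{thm:sumset}}

We let $w$ vary again, and regard $K$ as a subfield of $\R$. Choose an integer
$\kappa\ge5$ with $4\kappa+2\le(4+\epsilon)(\kappa-4)$, and put $N=w^2n/2$ and
$a=\kappa wn$. Fix $N$ prime ideals of norm at most $q$, and apply
Lemma~\ref{lemma:gen} to the products of $a$ distinct ones. This gives a set
$A\subset\OO_K\setminus\{0\}$ satisfying (\ref{eq:A}). By (\ref{eq:asym}) and
Lemma~\ref{lemma:box},
\[
\#A\ge W^{\kappa-3+o(1)}
\qquad\mbox{and}\qquad
\#(hA)\le(3h)^n\sqrt D\,q^a\le W^{4\kappa+3/2+o(1)}.
\]
Fix $w$, depending only on $h$ and $\epsilon$, so large that
$\#A\ge W^{\kappa-4}$ and $\#(hA)\le W^{4\kappa+2}$ for all $n$. Then
$\#(hA)\le(\#A)^{4+\epsilon}$.

The ratio of any two elements of $A$ is an $S$-unit, where $S$ consists of the
archimedean places and the $N$ chosen primes. So $A$ generates a group of rank
at most $n+N\le w^2n\le w^2\log\#A$. Letting $n\to\infty$ gives arbitrarily
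large sets. \qed

\section{The Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:sunit} already gives exponential growth in $r$ for each
$k\ge4$. What remains is to make the bound uniform in $k$ and $r$.

\subsection{The Case of Large $k$}

Here we follow the pigeonhole argument used for Theorem~\ref{thm:bssz} in
\cite[\S6]{BSSZ}, with $S$-units in place of units. By
Theorem~\ref{thm:tower} with $w=3$, there are absolute constants $R\ge1$ and
$q_0\ge2$ such that, for every power of two $n$, there is a totally real field
$K\subset\R$ of degree $n$ with $D\le R^n$ which has distinct prime ideals
$\mf p_1,\ldots,\mf p_n$ of norm at most $q_0$.

Apply Lemma~\ref{lemma:gen} to the $k^n$ ideals
$\mf p_1^{e_1}\cdots\mf p_n^{e_n}$ with $0\le e_i<k$. After changing signs if
necessary, we obtain a set $A\subset\OO_K$ of positive real numbers with
\[
\#A\ge\Big(\frac k{2R}\Big)^n
\qquad\mbox{and}\qquad
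\|\alpha\|\le\sqrt R\,q_0^k\quad\mbox{for all }\alpha\in A.
\]
By Lemma~\ref{lemma:box},
\[
\#(kA)\le\big(3k\sqrt R\,q_0^k\big)^n\le(6q_0R)^{kn}.
\]
Hence some $u>0$ is equal to $\alpha_1+\cdots+\alpha_k$ for at least
$\big(k/(12q_0R^2)\big)^{kn}$ tuples in $A^k$. If
\[
k\ge k_0=(12q_0R^2)^2,
\]
this number is at least $k^{kn/2}$.

The tuples $(\alpha_1/u,\ldots,\alpha_k/u)$ are distinct solutions of the unit
equation, and they are non-degenerate because their coordinates are positive.
Let $S$ consist of $\mf p_1,\ldots,\mf p_n$ and the archimedean places, and fix
$\alpha_0\in A$. All the coordinates lie in the group generated by
$\OO_S^{\times}$ and $\alpha_0/u$, whose rank is at most $2n$. Given $r\ge2$,
we take for $n$ the largest power of $2$ with $2n\le r$. Then $n>r/4$, and
there are at least $k^{kr/8}$ solutions.

\subsection{The Remaining Cases}

There are finitely many $k$ with $4\le k<k_0$. We apply
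Theorem~\ref{thm:sunit} to each of them with $s=r+1$, and embed $K$ in $\R$.
This gives absolute constants $c'>0$ and $r_0\ge2$ such that, for these $k$ and
all $r\ge r_0$, some finitely generated subgroup of $\R^\times$ of rank $r$
contains at least $\exp(c'r)$ non-degenerate solutions.

Finally, suppose that $k\ge4$ and $1\le r<r_0$, and let $\Gamma$ be generated
by $2$. The permutations of
\[
\big(2^{-1},\,2^{-2},\,\ldots,\,2^{-(k-1)},\,2^{-(k-1)}\big)
\]
give $k!/2$ non-degenerate solutions. Since $k!\ge k^{k/2}$ and
$k^{k/4}\ge2$, this number is at least $k^{k/4}$.

Theorem~\ref{thm:main} therefore holds with
\[
c=\min\Big\{\frac18,\ \frac{c'}{k_0\log k_0},\ \frac1{4r_0}\Big\}.
\]
This completes the proof. \qed

\end{document}
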